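\documentclass[11pt,a4paper,leqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand*{\dd}{\mathop{}\!\mathrm{d}}
\newcommand*{\R}{\mathbb{R}}
\newcommand*{\EE}{\mathbb{E}}
\newcommand*{\PP}{\mathbb{P}}
\newcommand*{\QQ}{\mathcal{Q}}
\newcommand*{\KK}{\mathcal{K}}
\newcommand*{\Ps}{\mathcal{P}}
\newcommand*{\ox}{\overline{x}}
\newcommand*{\oy}{\overline{y}}
\newcommand*{\oz}{\overline{z}}
\newcommand*{\Ga}{\Gamma_{\Theta^s}}
\newcommand*{\Gp}{\Gamma_{\Theta^s,+}}
\newcommand*{\Gt}{\widetilde{\Gamma}_{\Theta^s,+}}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\supp}{supp}

\numberwithin{equation}{section}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}

\begin{document}
\title[Lipschitz caloric capacity]{Lipschitz caloric capacity: Cantor sets, positive measures and time reversal}
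\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For $1/2<s\le 1$ we determine the full Lipschitz $s$-caloric capacity of corner-like Cantor sets in $\R^{n+1}$, up to constants independent of the contraction ratios. We prove that on every compact set this capacity is comparable to its version for positive measures. In contrast, it is not semi-additive, and there is a non-removable compact set of finite $(n+1)$-dimensional $s$-parabolic Hausdorff measure whose reflection in time is removable. For the heat equation this answers questions of Mateu, Prat and Tolsa in the negative.
\bigskip

\noindent\textbf{AMS 2020 Mathematics Subject Classification:} 42B20 (primary); 28A12, 31C15 (secondary).

\medskip

\noindent\textbf{Keywords:} Fractional heat equation, removable singularities, Cantor set, obstacle problem.
\end{abstract}

\maketitle

\section{Introduction}

Mateu, Prat and Tolsa \cite{MPrT} described the removable sets for Lipschitz solutions of the heat equation as the null sets of a capacity, and Hern\'andez \cite{H1} did the same for fractional heat equations. In \cite{H2}, Hern\'andez estimated two smaller capacities, both defined with positive measures, on a family of Cantor sets. The first goal of this article is to obtain that estimate for the capacity which governs removability, and for all contraction ratios. The second is to decide which of the three capacities are comparable on arbitrary compact sets.

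Fix $n\geq1$ and $1/2<s\le1$, and consider the operator
\[
\Theta^s:=(-\Delta_x)^s+\partial_t .
\]
Its fundamental solution $P_s$ vanishes for $t\le0$, and $\int P_s(x,t)e^{-ix\cdot\xi}\dd x=e^{-t|\xi|^{2s}}$ for $t>0$. (Another normalization of the exponent would only affect constants.) Points of $\R^{n}\times\R$ are written $\ox=(x,t)$, $\oy=(y,\tau)$, and for them $|\cdot|$ denotes the $s$-parabolic norm
\[
|\ox|:=\max\big\{|x|,|t|^{\frac1{2s}}\big\}.
\]
Balls, cubes, the Lipschitz constant $\Lip(u)$, the BMO norm $\|\cdot\|_{\ast,p_s}$ and the Hausdorff measure $\mathcal H^{n+1}_{p_s}$ all refer to the associated distance.

The Lipschitz caloric capacity $\Ga(F)$ of a compact set $F$ is the supremum of $|\langle T,1\rangle|$, where $T$ runs over the distributions with support in $F$ and
\begin{equation}\label{eq:adm}
\|\nabla_xP_s\ast T\|_\infty\le1,\qquad \|\partial_t^{\frac1{2s}}P_s\ast T\|_{\ast,p_s}\le1 .
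\end{equation}
Here $\partial_t^{\beta}u(x,t):=\int_\R (u(x,\tau)-u(x,t))|\tau-t|^{-1-\beta}\dd\tau$. By \cite{MPrT,H1}, $F$ is removable for the solutions of $\Theta^su=0$ with $\nabla_xu\in L^\infty$ and $\partial_t^{1/(2s)}u\in\mathrm{BMO}$ exactly when $\Ga(F)=0$. If only positive measures are allowed, one gets $\Gp$. If they must also satisfy \eqref{eq:adm} for the kernel $P_s(-\ox)$, one gets $\Gt$. Thus $\Gt\le\Gp\le\Ga$.

Let $d\ge2$ be the least integer with $d+1<d^{2s}$. A sequence $0<\lambda_j<1/d$ determines a corner-like Cantor set $E_\infty=\bigcap_kE_k$, where $E_k$ consists of $(d+1)^kd^{nk}$ cubes of side $\ell_k:=\lambda_1\cdots\lambda_k$ (see Section \ref{sec2}). Put
\[
\theta_j:=\frac{1}{(d+1)^jd^{nj}\ell_j^{n+1}}.
\]
The main theorem of \cite{H2} says that if $\lambda_j\le\tau_0<1/d$ for all $j$, then $\Gt(E_\infty)$ and $\Gp(E_\infty)$ are comparable to $(\sum_j\theta_j^2)^{-1/2}$, with constants depending on $\tau_0$. It is modeled on results for analytic and Riesz capacities \cite{MTV,MT,T2}. It gives no upper bound for $\Ga$, so it does not show that any of these sets is removable. Removability in the self-similar case $\theta_j\equiv1$ was proved in \cite{MPrT,H1}. Our first result is the following.

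\begin{thmA}
There is $C=C(n,s)$ such that, for every sequence $0<\lambda_j<1/d$ and every $k\in\{0,1,\dots,\infty\}$,
\[
C^{-1}\Bigg(\sum_{j=0}^k\theta_j^2\Bigg)^{-1/2}\le\Gt(E_k)\le\Ga(E_k)\le C\Bigg(\sum_{j=0}^k\theta_j^2\Bigg)^{-1/2}.
\]
In particular, $E_\infty$ is removable if and only if $\sum_j\theta_j^2=\infty$.
\end{thmA}

The passage from distributions to positive measures turns out to need no hypothesis on the set. Let $\Lambda(F)$ be the supremum of $|\langle T,1\rangle|$ over the distributions with support in $F$ and $\Lip(P_s\ast T)\le1$. Let $\Lambda_+(F)$ be the same supremum over positive measures.

\begin{thmB}
For every compact set $F\subset\R^{n+1}$,
\[
\Lambda(F)=\Lambda_+(F)\qquad\text{and}\qquad \Ga(F)\approx\Gp(F)\approx\Lambda(F).
\]
\end{thmB}

For analytic capacity and Lipschitz harmonic capacity, comparability with the positive version is due to Tolsa \cite{T1} and Volberg \cite{V}. Their proofs use $Tb$ theorems, and semi-additivity follows as a consequence. For the capacities defined by $\|P_s\ast T\|_\infty\le1$, Mart\'in-Ag\"uera and Prat \cite{MaPr} recently proved equality with the positive version, invariance under time reversal and subadditivity. In our setting $\nabla_xP_s$ is neither positive nor antisymmetric, and these methods do not apply directly. We instead replace $P_s\ast T$ by its least supercaloric majorant.

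It remains to compare $\Ga$ with $\Gt$. For $s=1$, the introduction of \cite{MPrT} raises three problems: whether these two capacities have the same null sets; whether the heat equation and its adjoint have the same removable sets; and whether removability is equivalent to parabolic pure unrectifiability, as the elliptic theory suggests. All three have a negative answer. Write $F^\ast:=\{(x,-t):(x,t)\in F\}$.

\begin{thmC}
Let $n\geq 1$ and $1/2<s\le1$.
\begin{enumerate}
\item There is a compact set $G\subset\R^{n+1}$ with $0<\mathcal H^{n+1}_{p_s}(G)<\infty$ such that
\[
\Gp(G)>0,\qquad \Ga(G^\ast)=0,\qquad \Gt(G)=0 .
\]
\item For every $\varepsilon>0$ there are disjoint compact sets $F_1,F_2$ such that
\[
\Ga(F_1)+\Ga(F_2)<\varepsilon\,\Gp(F_1\cup F_2).
\]
\end{enumerate}
\end{thmC}

When $s=1$, a subset of positive $\mathcal H^{n+1}_{p_s}$ measure of a regular $\mathrm{Lip}(1,1/2)$ graph has positive capacity $\Gt$ \cite[\S5]{MPrT}. So $G$ meets every such graph in a null set. That is, $G$ is purely unrectifiable in the sense of \cite{MPrT}, although it has finite measure and is not removable.

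Section \ref{sec2} lists the results we quote and describes the Cantor sets. Theorem B is proved in Section \ref{sec3}. Sections \ref{sec4}, \ref{sec5} and \ref{sec6} contain the proof of Theorem A. As in \cite{MT,T2,H2}, it uses martingale differences and the sign of the kernel at a corner of a cube. However, we split the kernel according to the time variable alone, which removes the dependence on $\tau_0$, and we need no local $Tb$ theorem. Theorem C is proved in Section \ref{sec7}, which is independent of Sections \ref{sec4}--\ref{sec6}.

\textit{About the notation}: The constants $c$, $C$ and those implicit in $\lesssim$, $\approx$ and $O(\cdot)$ depend only on $n$ and $s$, unless a subscript says otherwise. Balls are closed unless stated otherwise. We identify an integrable function with the measure that has it as density, and $\Phi_\#\nu$ is the image of $\nu$ under $\Phi$.

\section{Basic definitions and properties}\label{sec2}

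\subsection{The kernel and the capacities}
Write $P:=P_s$, $K:=\nabla_xP$ and $\delta_r(x,t):=(rx,r^{2s}t)$. The functions $P(\cdot,t)$, $t>0$, are strictly positive radial probability densities which form a convolution semigroup. We have $P\circ\delta_r=r^{-n}P$ and $K\circ\delta_r=r^{-n-1}K$. Since $2s>1$, the bounds of \cite{BG} give
\begin{equation}\label{eq:moment}
\int|x|P(x,t)\dd x\lesssim t^{\frac1{2s}}.
\end{equation}
For $t>0$ we have $K(x,t)=-x\,\omega(|x|,t)$ with $\omega$ continuous and positive. Moreover,
\begin{equation}\label{eq:CZ}
|K(\ox)|\lesssim\frac{|t|}{|\ox|^{n+1+2s}}\le\frac1{|\ox|^{n+1}},\qquad
|K(\ox)-K(\ox')|\lesssim\frac{|\ox-\ox'|}{|\ox|^{n+2}}\quad\text{if }|\ox-\ox'|\le\frac{|\ox|}2 .
\end{equation}
See \cite[Lemma 2.1, Theorem 2.2]{HMPr}; for $s=1$ these facts follow from the Gaussian formula. Balls of radius $r$ have volume $cr^{n+2s}$, so $K$ is locally integrable.

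For a compactly supported measure $\nu$ put
\[
\Ps\nu(\ox):=\int K(\ox-\oy)\dd\nu(\oy),\qquad \Ps^\ast\nu(\oy):=\int K(\ox-\oy)\dd\nu(\ox),
\]
and let $\Ps_1\nu$, $\Ps_1^\ast\nu$ be their first components. If $\nu\ge0$, put $[\nu]:=\sup_{\ox,r}r^{-n-1}\nu(B(\ox,r))$. We use three known results.

\begin{enumerate}
\item[(F1)] If $T$ satisfies \eqref{eq:adm}, then $\Lip(P\ast T)\lesssim1$. For $s=1$ this is due to Hofmann and Lewis, see \cite[\S3]{MPrT}. The general case is \cite[Theorem 2.1]{H1}.
\item[(F2)] If $\nu$ is a finite positive measure, then $\|\partial_t^{1/(2s)}P\ast\nu\|_{\ast,p_s}\lesssim[\nu]$. See \cite[\S4]{MPrT} and \cite[Lemma 4.2]{HMPr}.
\item[(F3)] Let $\nu\geq0$ be supported on $F$, with $[\nu]\le1$. If the operators with kernels $K(\ox-\oy)\chi_{|\ox-\oy|>\varepsilon}$, $\varepsilon>0$, have norm at most $1$ on $L^2(\nu)$, then $\Gt(F)\gtrsim\nu(F)$. See \cite[\S5]{MPrT} and \cite[Theorem 4.3]{H1}.
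\end{enumerate}

It is convenient to work with
\[
\gamma(F):=\sup\big\{\nu(F):\ \nu\ge0,\ \supp\nu\subset F,\ [\nu]\le1,\ \|\Ps\nu\|_\infty\le1\big\},
\]
and with $\gamma^\ast(F)$, defined in the same way using $\Ps^\ast$. As $K$ is odd in $x$, we have $\gamma^\ast(F)=\gamma(F^\ast)$. Both are translation invariant and homogeneous of degree $n+1$ under $\delta_r$.

Suppose that positive measures $\nu_m$, supported in a fixed compact set, converge weakly to $\nu$. Then their potentials converge as distributions. So upper bounds for $\Lip(P\ast\nu_m)$, $\|\Ps\nu_m\|_\infty$, $\|\Ps^\ast\nu_m\|_\infty$ and $[\nu_m]$ are inherited by $\nu$. In particular, $\gamma$ and $\gamma^\ast$ are continuous along decreasing sequences of compact sets.

\subsection{The Cantor sets}
Start with $E_0=Q^0:=[0,1]^{n+1}$ and $\ell_0=1$. A cube of generation $j$ is a product of $n$ spatial intervals of length $\ell_j$ and a time interval of length $\ell_j^{2s}$. In each spatial interval take $d$ equally spaced closed intervals of length $\ell_{j+1}$, the two extreme ones containing its endpoints. In the time interval take in the same way $d+1$ intervals of length $\ell_{j+1}^{2s}$. Their products are the $M:=(d+1)d^n$ children of the cube.

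Let $\QQ^j$ be the family of cubes of generation $j$, and $E_j$ their union. Let $\mu$ be the probability measure on $E:=E_\infty$ with $\mu(Q)=M^{-j}=\theta_j\ell_j^{n+1}$ for $Q\in\QQ^j$. It is a product of $n+1$ measures on the line. Until the end of Section \ref{sec6}, $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ refer to $L^2(\mu)$ when applied to functions on $E$. We write $\langle f\rangle_Q$ for the $\mu$-average of $f$ on $Q$, and
\[
S_jf:=\sum_{Q\in\QQ^j}\langle f\rangle_Q\chi_Q,\qquad D_j:=S_{j+1}-S_j .
\]

An \emph{$i$-slab} is a set $\R^n\times I$, where $I$ is a time interval of generation $i$. The spatial gaps between cubes may be arbitrarily small. But two $(i+1)$-slabs inside one $i$-slab are at distance $\gtrsim\ell_i$, because $(d+1)d^{-2s}<1$. For $\ox,\oy\in E_{i+1}$ define
\[
K_i(\ox,\oy):=\begin{cases}K(\ox-\oy)&\text{if $\ox,\oy$ are in the same $i$-slab and in different $(i+1)$-slabs,}\\ 0&\text{otherwise.}\end{cases}
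\]
These kernels have disjoint supports, and $K(\ox-\oy)=\sum_iK_i(\ox,\oy)$ on $E\times E$. Let $\KK_i$ be the operator on $L^2(\mu)$ with kernel $K_i$, and put
\[
\KK_{j,k}:=\sum_{j\le i<k}\KK_i,\qquad \sigma_{j,k}:=\sum_{j\le i<k}\theta_i^2 .
\]
Label the cubes of $\QQ^i$ in a given $i$-slab by $q\in\{1,\dots,d^i\}^n$, in the natural order. If $\ox$ and $\oy$ lie in the same $i$-slab, in the cubes labeled $q$ and $q'$, set
\[
W_i(\ox,\oy):=M^i(1+|q-q'|)^{-n-2}.
\]
If they lie in different $i$-slabs, set $W_i(\ox,\oy):=0$.

\begin{lem}\label{lem:basic}
The following hold.
\begin{enumerate}
\item[(a)] $|K_i|\lesssim\theta_iW_i$, and $\int W_i(\ox,\oy)\dd\mu(\oy)\lesssim1$.
\item[(b)] If $a\ge i$, the oscillation of $K_i$ in either variable over a cube of $\QQ^a$ is $\lesssim d^{i-a}\theta_iW_i$.
\item[(c)] If $a\le i$ and $R\in\QQ^a$, then $\int_R\int_{E\setminus R}W_i\dd\mu\dd\mu\lesssim d^{a-i}\mu(R)$.
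\item[(d)] Let $\ox\in E$ and $\beta>0$. The $\mu$-integral of $|x-y|^{-n-1}$ over the points $\oy$ in the $i$-slab of $\ox$ with $|x-y|\ge\beta\ell_i$ is $\lesssim_\beta\theta_i$.
\end{enumerate}
\end{lem}

\begin{proof}
The cubes are disjoint, so $|x-y|\ge\ell_i(\max_m|q_m-q'_m|-1)$. Also $\ell_i^{-n-1}=\theta_iM^i$. Summing over $q'$ gives (d). On the support of $K_i$ we have $|t-\tau|\approx\ell_i^{2s}$, and hence $|\ox-\oy|\gtrsim\ell_i(1+|q-q'|)$. So (a) follows from the first bound in \eqref{eq:CZ}.

If $a-i$ is bounded, (b) follows from (a). Otherwise it follows from the second bound in \eqref{eq:CZ}, since a cube of $\QQ^a$ lies in a single $(i+1)$-slab and $\ell_a\le d^{i-a}\ell_i$.

For (c), fix an $i$-slab meeting $R$. The labels of the cubes contained in $R$ form a discrete cube of side $d^{i-a}$. Given $v\in\mathbb Z^n$, the proportion of these labels $q$ for which $q+v$ leaves the discrete cube is at most $n|v|d^{a-i}$. Finally, $\sum_v|v|(1+|v|)^{-n-2}<\infty$.
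\end{proof}

\section{The reduction to positive measures}\label{sec3}

The next lemma combines two classical features of the obstacle problem: the Lewy--Stampacchia inequality \cite{LSt}, and the fact that the solution inherits the modulus of continuity of the obstacle (see for instance \cite{Si}). We give a direct proof, using the iteration familiar from optimal stopping.

\begin{lem}\label{lem:obstacle}
For every real $f\in C_c^\infty(\R^{n+1})$ there is a function $g$ such that
\[
0\le g\le f^+,\qquad \int g\ge\int f,\qquad \Lip(P\ast g)\le\Lip(P\ast f).
\]
\end{lem}

\begin{proof}
For $\varepsilon>0$ let $k=k_\varepsilon:=\varepsilon^{-1}e^{-t/\varepsilon}P(x,t)$, a probability density on $\R^{n+1}$. The semigroup property gives $k\ast P=(1-e^{-t/\varepsilon})P$, that is,
\begin{equation}\label{eq:res}
P-k\ast P=\varepsilon k .
\end{equation}
Put $u:=P\ast f$ and $U:=P\ast f^+$. The function $U$ is bounded and vanishes for $t$ near $-\infty$. It satisfies $U\ge u^+$ and, by \eqref{eq:res}, $k\ast U\le U$. Define
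\[
w_0:=0,\qquad w_{m+1}:=\max\{u,k\ast w_m\}.
\]
By induction, $w_m\le w_{m+1}\le U$ and $\Lip(w_m)\le\Lip(u)$. So the limit $w$ satisfies
\[
0\le w\le U,\qquad \Lip(w)\le\Lip(u),\qquad w=\max\{u,k\ast w\}.
\]
Let $g_\varepsilon:=(w-k\ast w)/\varepsilon$. Since $w\ge u$, identity \eqref{eq:res} yields
\begin{equation}\label{eq:LS}
0\le g_\varepsilon=\frac{(u-k\ast w)^+}{\varepsilon}\le\frac{(u-k\ast u)^+}{\varepsilon}=(k\ast f)^+\le k\ast f^+ .
\end{equation}
The function $P\ast w$ is finite everywhere, because $0\le w\le U$. So \eqref{eq:res} also gives $P\ast g_\varepsilon=k\ast w$. Hence $\Lip(P\ast g_\varepsilon)\le\Lip(u)$, and
\[
P\ast g_\varepsilon\ge k\ast u=P\ast(k\ast f).
\]
Integrating this inequality in $x$ at time $t$, we get $\int_{\{\tau<t\}}g_\varepsilon\ge\int_{\{\tau<t\}}k\ast f$. Letting $t\to\infty$ gives $\int g_\varepsilon\ge\int f$.

The functions $k_\varepsilon$ are parabolic dilates of $k_1$, so $k_\varepsilon\ast f^+\to f^+$ in $L^1$ as $\varepsilon\to0$. By \eqref{eq:LS}, $g_\varepsilon-\min\{g_\varepsilon,f^+\}\to0$ in $L^1$. Along a sequence, $\min\{g_\varepsilon,f^+\}$ converges weakly in $L^1$ to some $g$ with $0\le g\le f^+$, and then so does $g_\varepsilon$. Thus $\int g\ge\int f$. The convolution of $P(-\,\cdot)$ with a test function is bounded, so $P\ast g_\varepsilon\to P\ast g$ as distributions. The Lipschitz bound follows.
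\end{proof}

\begin{lem}\label{lem:growth}
If $\nu\ge0$ has compact support and $\Lip(P\ast\nu)\le1$, then $[\nu]\lesssim1$.
\end{lem}

\begin{proof}
By mollification we may assume that $\nu$ is smooth. Let $u:=P\ast\nu$, $B:=B((x,t),r)$ and $t_\pm:=t\pm2r^{2s}$. By positivity, the semigroup property and \eqref{eq:moment},
\[
\frac{\nu(B)}{r^n}\lesssim\int_{\{\tau>t_-\}}P(x-y,t_+-\tau)\dd\nu(\oy)
=\int P(y,4r^{2s})\big(u(x,t_+)-u(x-y,t_-)\big)\dd y\lesssim r. \qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem B]
Let $T$ be admissible for $\Lambda(F)$, with $a:=|\langle T,1\rangle|>0$. After multiplying by a unimodular constant and taking the real part, we may assume that $T$ is real and $\langle T,1\rangle=a$.

Let $\varphi_m\geq0$ be standard mollifiers with shrinking supports, and $f_m:=T\ast\varphi_m$. Then $\int f_m=a$ and $\Lip(P\ast f_m)\le1$. Apply Lemma \ref{lem:obstacle}, and multiply the result by a constant in $(0,1]$. We obtain $0\le g_m\le f_m^+$ with $\int g_m=a$ and $\Lip(P\ast g_m)\le1$. A weak limit of the $g_m$ is a positive measure of mass $a$, admissible for $\Lambda_+(F)$. Hence $\Lambda=\Lambda_+$.

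Now (F2), (F1) and Lemma \ref{lem:growth} give
\begin{equation}\label{eq:chain}
\gamma(F)\lesssim\Gp(F)\le\Ga(F)\lesssim\Lambda(F)=\Lambda_+(F)\lesssim\gamma(F),
\end{equation}
which completes the proof.
\end{proof}

\section{The upper \texorpdfstring{$L^2$}{L2}-estimate and the lower bound for the capacity}\label{sec4}

\begin{lem}\label{lem:upper}
For $j<k$ and $f\in L^2(\mu)$ we have $\|\KK_{j,k}f\|\lesssim\sigma_{j,k}^{1/2}\|f\|$.
\end{lem}

\begin{proof}
Put $e_i(f):=\sum_{a\ge0}d^{-|a-i|/2}\|D_af\|$. By Young's inequality, $\sum_ie_i(f)^2\lesssim\|f\|^2$. So by the Cauchy--Schwarz inequality it suffices to prove, for real $f$ and $g$, that
\begin{equation}\label{eq:onescale}
|\langle\KK_if,g\rangle|\lesssim\theta_i\big(e_i(f)\|g\|+\|f\|e_i(g)\big).
\end{equation}
For $a\ge i$, the function $D_af$ has mean zero on each cube of $\QQ^a$. Lemma \ref{lem:basic}(a),(b) and Schur's test give $\|\KK_iD_af\|\lesssim d^{i-a}\theta_i\|D_af\|$, and the same holds for the adjoint of $\KK_i$. So on the left side of \eqref{eq:onescale} we may replace $f$ and $g$ by $f':=S_if$ and $g':=S_ig$.

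Inside an $i$-slab, $f'$ and $g'$ do not depend on time. Exchanging the spatial variables $x$ and $y$ preserves $\mu\times\mu$ and changes the sign of $K_i$. Therefore
\[
2\langle\KK_if',g'\rangle=\iint K_i(\ox,\oy)\Big[\big(f'(\oy)-f'(\ox)\big)g'(\ox)+f'(\ox)\big(g'(\ox)-g'(\oy)\big)\Big]\dd\mu\dd\mu .
\]
For $a<i$, the function $D_af$ is constant on the cubes of $\QQ^{a+1}$. By Lemma \ref{lem:basic}(c),
\[
\iint W_i(\ox,\oy)|D_af(\ox)-D_af(\oy)|^2\dd\mu\dd\mu\lesssim d^{a-i}\|D_af\|^2 .
\]
Minkowski's inequality gives $\iint W_i|f'(\ox)-f'(\oy)|^2\dd\mu\dd\mu\lesssim e_i(f)^2$, and likewise for $g$. Now \eqref{eq:onescale} follows from Lemma \ref{lem:basic}(a) and the Cauchy--Schwarz inequality.
\end{proof}

Since $M>d^{n+1}$, we can fix $\lambda_\ast=\lambda_\ast(n,s)<1/d$ with $\kappa:=(M\lambda_\ast^{n+1})^{-1}<1$. Then
\begin{equation}\label{eq:decay}
\theta_i\le\kappa\,\theta_{i-1}\qquad\text{whenever }\lambda_i\ge\lambda_\ast .
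\end{equation}

\begin{thm}\label{thm:lowercap}
For $0\le k\le\infty$ we have $\Gt(E_k)\gtrsim\big(\sum_{j=0}^k\theta_j^2\big)^{-1/2}$.
\end{thm}

\begin{proof}
If $k<\infty$, then $E_k$ contains the Cantor set obtained by setting $\lambda_j:=\lambda_\ast$ for $j>k$. For that set $\sum_{j>k}\theta_j^2\lesssim\theta_k^2$, by \eqref{eq:decay}. So we may assume that $k=\infty$ and that $\sigma:=\sum_j\theta_j^2$ is finite.

A ball of radius $r\in[\ell_{j+1},\ell_j)$ meets $O(1)$ cubes of $\QQ^j$, so its measure is $\lesssim M^{-j}\lesssim\theta_{j+1}r^{n+1}$. Since $\theta_0=1$, we get $[\mu]\lesssim\sigma^{1/2}$.

We claim that the truncated operators in (F3) have norm $\lesssim\sigma^{1/2}$ on $L^2(\mu)$. For $\varepsilon\ge1$ their kernels are $O(1)$. For $\ell_{j+1}\le\varepsilon<\ell_j$, write
\[
K(\ox-\oy)\chi_{|\ox-\oy|>\varepsilon}=\sum_{i\le j}K_i-\sum_{i\le j}K_i\chi_{|\ox-\oy|\le\varepsilon}+\sum_{i>j}K_i\chi_{|\ox-\oy|>\varepsilon}.
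\]
Lemma \ref{lem:upper} applies to the first sum. The second has $O(1)$ nonzero terms, since $|\ox-\oy|\gtrsim\ell_i$ on the support of $K_i$. Each has norm $\lesssim\theta_i$ by Schur's test. In the third sum, $\ox$ and $\oy$ lie in the same $(j+1)$-slab, which forces $|x-y|>\ell_{j+1}$. So its norm is $\lesssim\theta_{j+1}$, by Lemma \ref{lem:basic}(d) and Schur's test.

This proves the claim, and (F3) applies to $c\,\sigma^{-1/2}\mu$.
\end{proof}

\section{The lower \texorpdfstring{$L^2$}{L2}-estimate}\label{sec5}

Inequality \eqref{eq:window} below is a version of the corner estimate in \cite[\S5]{T2} and \cite[\S5]{H2}. We sum it over all windows of a fixed length. This takes the place of the stopping time argument of those papers.

\begin{lem}\label{lem:lower}
For $j<k$ and $Q\in\QQ^j$ we have $\|\chi_Q\KK_{j,k}\chi_Q\|^2\gtrsim\sigma_{j,k}\,\mu(Q)$.
\end{lem}

\begin{proof}
The set $E\cap Q$ is a dilated copy of the Cantor set with ratios $(\lambda_{j+i})_{i\geq1}$, whose densities are $\theta_{j+i}/\theta_j$. By homogeneity we may assume $j=0$.

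For $0\le i<k$, let $g_i$ be the first component of $-\KK_i1$, and let $\vartheta_i:=\theta_i$. For all other $i\in\mathbb Z$ put $g_i:=0$ and $\vartheta_i:=0$. Let
\[
g:=\sum_ig_i,\qquad p_a:=\sum_id^{-|i-a|}\vartheta_i,
\]
and set $S_a:=S_0$ for $a<0$. We claim that for all integers $a$ and $h\ge1$, with $b:=a+h$,
\begin{equation}\label{eq:window}
\sum_{a\le i<b}\vartheta_i\lesssim p_a+p_b+M^{h/2}\|S_bg-S_ag\| ,
\end{equation}
where the implicit constant does not depend on $h$.

Assume the claim, square it and sum over $a\in\mathbb Z$. Each $i$ belongs to $h$ windows $[a,b)$, and $\sum_ap_a^2\lesssim\sigma_{0,k}$. By orthogonality we obtain
\[
h\,\sigma_{0,k}\le C\sigma_{0,k}+ChM^h\|g\|^2 .
\]
Taking $h=\lceil 2C\rceil$ proves the lemma.

To prove \eqref{eq:window}, call an integer $i$ \emph{separated} if $i=0$, or if $i\ge1$ and $\lambda_i\le\lambda_\ast$. Let $m$ be the first separated integer in $[a,b)$, or $m:=b$ if there is none. By \eqref{eq:decay}, $\vartheta_i\le\kappa\vartheta_{i-1}$ whenever $i$ is not separated. Hence
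\begin{equation}\label{eq:initial}
\sum_{a-1\le i<m}\vartheta_i\lesssim\vartheta_{a-1}\lesssim p_a .
\end{equation}
So we may assume $m<\min\{b,k\}$, and then $m\ge0$.

Let $R\in\QQ^m$ be a cube that is not last among its siblings in the $x_1$ direction, or $R=Q^0$ if $m=0$. Let $R'\in\QQ^b$ be the descendant of $R$ with all coordinates maximal. Let $R''\supset R$ be its ancestor of generation $\max\{a,0\}$. As $R$ varies, the cubes $R'$ have total measure at least $M^{-h}/2$. Thus it suffices to show that
\begin{equation}\label{eq:corner}
\langle g\rangle_{R'}-\langle g\rangle_{R''}\ge c\sum_{m\le i<b}\vartheta_i-C(p_a+p_b).
\end{equation}

We first bound the error terms. For $i<a$, Lemma \ref{lem:basic}(b) gives $|\langle g_i\rangle_{R'}-\langle g_i\rangle_{R''}|\lesssim d^{i-a}\vartheta_i$. Next, let $V\in\QQ^v$ with $v\le i$. By spatial antisymmetry, $\int_V\int_VK_i\dd\mu\dd\mu=0$. So Lemma \ref{lem:basic}(c) gives $|\langle g_i\rangle_V|\lesssim d^{v-i}\vartheta_i$, and this average is zero if $V=Q^0$. Together with \eqref{eq:initial} and $|g_i|\lesssim\vartheta_i$, this yields
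\[
\sum_{i\ge a}|\langle g_i\rangle_{R''}|\lesssim p_a,\qquad \sum_{i\ge b}|\langle g_i\rangle_{R'}|\lesssim p_b,\qquad \sum_{a\le i<m}|\langle g_i\rangle_{R'}|\lesssim p_a .
\]

It remains to estimate $\langle g_i\rangle_{R'}$ for $m\le i<\min\{b,k\}$. This is an integral over $\ox\in R'$ and $\oy\in E$. Let $I$ be the projection of $R'$ on the $x_1$ axis. We split according to the position of $y_1$.
\begin{itemize}
\item The region $y_1\in I$ contributes $0$, as one sees by exchanging $x_1$ and $y_1$.
\item If $y_1$ is to the left of $I$, the integrand is nonnegative. In the ancestor of $R'$ of generation $i$, take the cube of $\QQ^{i+2}$ with all coordinates minimal. For $\oy$ in this cube we have $x_1-y_1\ge\ell_i-\ell_{i+1}-\ell_{i+2}\ge\ell_i/4$, $|x-y|\lesssim\ell_i$ and $t-\tau\approx\ell_i^{2s}$. There the integrand is $\gtrsim\ell_i^{-n-1}$, so this region contributes at least $c\,\theta_i$.
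\item If $y_1$ is to the right of $I$, then $m\ge1$. By the choice of $R$ and $R'$, we have $y_1-x_1\ge\ell_{m-1}(1-d\lambda_\ast)/(d-1)$. The $K_i$ have disjoint supports, so Lemma \ref{lem:basic}(d) bounds the contribution of this region, summed over all $i\geq m$, by $C\theta_{m-1}$. This is $\lesssim p_a$ by \eqref{eq:initial}.
\end{itemize}
This proves \eqref{eq:corner}.
\end{proof}

\section{The upper bound for the capacity}\label{sec6}

We show that the density martingale of a measure with bounded potential must grow. In qualitative form this idea goes back to Garnett \cite{G}.

\begin{thm}\label{thm:uppercap}
For every integer $N\ge0$ we have $\gamma(E_N)\lesssim\big(\sum_{j=0}^N\theta_j^2\big)^{-1/2}$.
\end{thm}

\begin{proof}
Let $\nu\neq0$ be admissible for $\gamma(E_N)$. For $0\le j\le N$ put
\[
b_j:=\sum_{Q\in\QQ^j}\frac{\nu(Q)}{\mu(Q)}\chi_Q,\qquad B_j:=\|b_j\| .
\]
This is a martingale, so $\nu(E_N)=B_0\le B_1\le\cdots$ and $\|b_k-b_j\|^2=B_k^2-B_j^2$ for $j<k$. Since $[\nu]\le1$,
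\begin{equation}\label{eq:bj}
\theta_j\|b_j\|_\infty\lesssim1 .
\end{equation}

\emph{Step 1: $|\KK_{j,k}b_k|\lesssim1$ on $E$ for $0\le j<k\le N$.}
Let $\ox\in E$. Take $t_0$ slightly smaller than the initial time of the $k$-slab of $\ox$. The hyperplane $\{\tau=t_0\}$ misses $E_N$, so $\Ps\nu$ is continuous near it and $|\Ps\nu(\cdot,t_0)|\le1$. Since $K$ vanishes for negative times, the semigroup property gives
\[
\sum_{i<k}\int K_i(\ox,\oy)\dd\nu(\oy)=\int_{\{\tau<t_0\}}K(\ox-\oy)\dd\nu(\oy)=\int P(x-y,t-t_0)\,\Ps\nu(y,t_0)\dd y .
\]
This has modulus at most $1$. The same holds with $j$ in place of $k$, so the sum over $j\le i<k$ has modulus at most $2$.

The measures $\nu$ and $b_k\mu$ give the same mass to each cube of $\QQ^k$. By Lemma \ref{lem:basic}(a),(b) and \eqref{eq:bj}, for $i<k$,
\[
\bigg|\int K_i(\ox,\oy)\dd(\nu-b_k\mu)(\oy)\bigg|\lesssim d^{i-k}\frac{\theta_i}{\theta_k}\le\Big(\frac{d+1}{d^2}\Big)^{k-i}\le\Big(\frac34\Big)^{k-i}.
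\]
Here we used $\theta_i/\theta_{i+1}=M\lambda_{i+1}^{n+1}\le(d+1)/d$. Summing over $i$ completes this step.

\emph{Step 2: there is $C_1=C_1(n,s)$ such that, for $0\le j<k\le N$,}
\begin{equation}\label{eq:key}
B_j^2\,\sigma_{j,k}\le C_1+C_1\,\sigma_{j,k}\,(B_k^2-B_j^2).
\end{equation}
For $\ox\in Q\in\QQ^j$ and $j\le i<k$, put $r_i(\ox):=\int_{E\setminus Q}K_i(\ox,\oy)b_j(\oy)\dd\mu(\oy)$. The Cauchy--Schwarz inequality and Lemma \ref{lem:basic}(a),(c) give $\|r_i\|^2\lesssim d^{j-i}\theta_i^2B_j^2$. This is $\lesssim d^{j-i}$, by \eqref{eq:bj} and $B_j\le B_i$. Now
\[
\sum_{Q\in\QQ^j}\frac{\nu(Q)}{\mu(Q)}\chi_Q\KK_{j,k}\chi_Q=\KK_{j,k}b_k-\sum_{j\le i<k}r_i-\KK_{j,k}(b_k-b_j).
\]
By Lemma \ref{lem:lower}, the squared norm of the left side is $\gtrsim B_j^2\sigma_{j,k}$. The first two terms on the right have norm $O(1)$, and Lemma \ref{lem:upper} applies to the third. This gives \eqref{eq:key}.

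\emph{Step 3: iteration.}
Put $j_0:=0$. Given $j_m$, let $j_{m+1}$ be the least $k\in(j_m,N]$ with $B_{j_m}^2\sigma_{j_m,k}\ge2C_1$. If there is no such $k$, put $j_{m+1}:=N+1$ and stop. By minimality and \eqref{eq:bj}, in both cases
\[
B_{j_m}^2\,\sigma_{j_m,j_{m+1}}\le2C_1+B_{j_m}^2\theta_{j_{m+1}-1}^2\lesssim1 .
\]
If $j_{m+1}\le N$, then \eqref{eq:key} gives $B_{j_{m+1}}^2\ge\big(1+\frac1{2C_1}\big)B_{j_m}^2$. Therefore
\[
\sum_{j=0}^N\theta_j^2=\sum_m\sigma_{j_m,j_{m+1}}\lesssim\sum_mB_{j_m}^{-2}\lesssim B_0^{-2}=\nu(E_N)^{-2}. \qedhere
\]
\end{proof}

Theorem A follows from Theorems \ref{thm:lowercap} and \ref{thm:uppercap} and from \eqref{eq:chain}. For the upper bound when $k=\infty$, use $E_\infty\subset E_N$ and let $N\to\infty$.

\section{Cantor sets without temporal symmetry}\label{sec7}

The examples are built from a heavy flat layer of mass, followed in time by a light oscillating layer. The flat layer creates almost no spatial gradient. Under $\Ps$, the oscillation is felt only by the light layer, while under $\Ps^\ast$ it is also felt by the heavy one. When we repeat this pattern on many scales, $\Ps\mu$ and $\Ps^\ast\mu$ behave like random walks with very different variances. In this section $\mu$ denotes a new measure, constructed below.

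\subsection{Iteration of patterns}
The \emph{cells of mesh $h$} are the sets $Q=\oz_Q+\delta_h([-\frac12,\frac12)^{n+1})$ with $\oz_Q\in\delta_h(\mathbb Z^{n+1})$. They partition $\R^{n+1}$. Each has volume $h^{n+2s}$ and diameter at most $\sqrt n\,h$, and contains the open ball of center $\oz_Q$ and radius $h/2$.

\begin{lem}\label{lem:discrete}
Let $f$ be supported in $B(0,R)$, with $|f|\le A$. For each cell $Q$ of mesh $h$, let $\nu_Q$ be a signed measure on $B(\oz_Q,h/4)\cap B(0,R)$, with total mass $\int_Qf$ and total variation at most $Ah^{n+2s}$. Then, for every cell $Q$ and every $\ox\in Q$,
\[
\bigg|\sum_{Q'\ne Q}\Ps\nu_{Q'}(\ox)-\Ps f(\oz_Q)\bigg|\le C_2\,A\,h^{2s-1}\log(2+R/h),
\]
where $C_2=C_2(n,s)$. The same holds for $\Ps^\ast$.
\end{lem}

\begin{proof}
There are $O(1)$ cells $Q'$ with $|\oz_Q-\oz_{Q'}|<4\sqrt n\,h$. For these, \eqref{eq:CZ} gives $|\Ps(f\chi_{Q'})(\oz_Q)|\lesssim Ah^{2s-1}$, and also $|\Ps\nu_{Q'}(\ox)|\lesssim Ah^{2s-1}$ if $Q'\neq Q$.

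For any other cell, compare both $\Ps\nu_{Q'}(\ox)$ and $\Ps(f\chi_{Q'})(\oz_Q)$ with $K(\oz_Q-\oz_{Q'})\int_{Q'}f$. By \eqref{eq:CZ} and $s\le1$, the error is
\[
\lesssim\frac{Ah^{n+2s+1}}{|\oz_Q-\oz_{Q'}|^{n+2}}\lesssim Ah^{2s-1}\int_{Q'}\frac{\dd\oy}{|\oz_Q-\oy|^{n+2s}} .
\]
Summing over those cells that meet $B(0,R)$ gives the result.
\end{proof}

A \emph{pattern} is a bounded probability density with compact support. Let $f\geq0$ be bounded and compactly supported, with mass $m>0$. Its \emph{normalization} is the pattern $\rho:=m^{-1}(\delta_r)_\#f$, where $r^{n+1}=1/m$. It satisfies
\[
[\rho]=[f],\qquad \Ps\rho=\Ps f\circ\delta_r^{-1},\qquad \Ps^\ast\rho=\Ps^\ast f\circ\delta_r^{-1},\qquad \gamma^\ast(\supp\rho)=m^{-1}\gamma^\ast(\supp f).
\]

Let $\rho_1,\rho_2,\dots$ be patterns. Fix $R_j\ge2\sqrt n$ with $\supp\rho_j\subset B(0,R_j/2)$. Given meshes $h_j<1$, let $\mathcal A_j$ be the set of cells $Q$ of mesh $h_j$ with $p_Q:=\int_Q\rho_j>0$. These cells, as well as $Q^0$, lie in $B(0,R_j)$. For $Q\in\mathcal A_j$ put
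\[
\Phi_Q(\oy):=\oz_Q+\delta_{r_Q}\oy,\qquad r_Q:=p_Q^{1/(n+1)}.
\]
Then $\Ps\big(p_Q(\Phi_Q)_\#\nu\big)=\Ps\nu\circ\Phi_Q^{-1}$, and likewise for $\Ps^\ast$. Since $p_Q\le\|\rho_j\|_\infty h_j^{n+2s}$ and $2s>1$, we have $r_Q=o(h_j)$ as $h_j\to0$. We always take $h_j$ so small that
\begin{equation}\label{eq:sep}
\Phi_Q\big(B(0,R_{j+1})\big)\subset B(\oz_Q,h_j/20)\qquad\text{for all }Q\in\mathcal A_j .
\end{equation}
We also put $\varepsilon_j:=C_2\|\rho_j\|_\infty h_j^{2s-1}\log(2+R_j/h_j)$, which tends to $0$ with $h_j$.

Let $Q_1,Q_2,\dots$ be independent random cells, with $\PP(Q_j=Q)=p_Q$ for $Q\in\mathcal A_j$. Let $L\ge1$ be a bounded stopping time for this sequence. The possible values of $(Q_1,\dots,Q_L)$ are called \emph{leaves}, and their initial segments are called \emph{nodes}. For a word $w=(Q_1,\dots,Q_k)$, put $|w|:=k$, $p_w:=p_{Q_1}\cdots p_{Q_k}$ and $\Phi_w:=\Phi_{Q_1}\circ\dots\circ\Phi_{Q_k}$. The cubes $F_w:=\Phi_w(Q^0)$ corresponding to the leaves are disjoint, and $F_w$ has side $p_w^{1/(n+1)}$. Define
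\[
F:=\bigcup_{w\text{ leaf}}F_w,\qquad \mu:=\sum_{w\text{ leaf}}p_w(\Phi_w)_\#\chi_{Q^0}.
\]
Then $\mu$ is a probability measure on $F$ with bounded density.

\begin{lem}\label{lem:tree}
Suppose that $\sum_{j\le\max L}\varepsilon_j\le1$. Then:
\begin{enumerate}
\item[(a)] $[\mu]\lesssim1+\sup_j[\rho_j]$.
\item[(b)] If $w=(Q_1,\dots,Q_k)$ is a leaf, then $\Ps^\ast\mu=\sum_{j\le k}\Ps^\ast\rho_j(\oz_{Q_j})+O(1)$ on $F_w$.
\item[(c)] $\|\Ps\mu\|_\infty\le C+\sup_j\|\Ps\rho_j\|_\infty+\max\big|\sum_{j\le k}\Ps\rho_j(\oz_{Q_j})\big|$, where the maximum is over all nodes $(Q_1,\dots,Q_k)$.
\end{enumerate}
\end{lem}

\begin{proof}
For a node $w$, write the part of $\mu$ coming from the leaves that extend $w$ as $p_w(\Phi_w)_\#\mu_w$. Then $\mu_w$ is a probability measure on $B(0,R_{|w|+1})$. If $w$ is a leaf, then $\mu_w=\chi_{Q^0}$. Otherwise, with $j=|w|+1$,
\[
\mu_w=\sum_{Q\in\mathcal A_j}p_Q(\Phi_Q)_\#\mu_{wQ}.
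\]

Let $B$ be a ball meeting $F$. Let $w$ be the longest common initial segment of the leaves whose cubes meet $B$. Let $r$ be the radius of $B':=\Phi_w^{-1}(B)$. By homogeneity, for (a) it suffices to bound $r^{-n-1}\mu_w(B')$. If $w$ is a leaf, this is $O(1)$. Otherwise $B'$ meets two of the balls $B(\oz_Q,h_j/20)$, so $r\gtrsim h_j$. Then $\mu_w(B')\le\int_{CB'}\rho_j\lesssim[\rho_j]r^{n+1}$. This proves (a).

If $w$ is not a leaf and $\ox$ lies in a cell $Q$ of mesh $h_j$, Lemma \ref{lem:discrete} gives
\begin{equation}\label{eq:recursion}
\big|\Ps\mu_w(\ox)-\Ps\rho_j(\oz_Q)-\Ps\mu_{wQ}(\Phi_Q^{-1}\ox)\big|\le\varepsilon_j ,
\end{equation}
where the term with $\mu_{wQ}$ is absent if $Q\notin\mathcal A_j$. The same holds for $\Ps^\ast$. Start at the empty word and iterate \eqref{eq:recursion}, until we reach a leaf or a cell outside $\mathcal A_j$. Since $\Ps\chi_{Q^0}$ and $\Ps^\ast\chi_{Q^0}$ are bounded, (b) and (c) follow.
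\end{proof}

\subsection{The two-layer pattern}
Fix an even function $\phi\in C_c^\infty(\R^n)$ with $0\le\phi\le1$ and $\phi=1$ on $[-1,1]^n$.

\begin{lem}\label{lem:pattern}
For every small $\eta>0$ there are a pattern $\rho$, even in $x$, and a function $\zeta$, odd in $x$, with $|\zeta|\le1$ and
\begin{gather*}
[\rho]\lesssim1,\qquad |\Ps\rho|+|\Ps^\ast\rho|\lesssim\eta,\qquad |\Ps(\zeta\rho)|\lesssim1,\\
\int|\Ps\rho|^2\rho\lesssim\eta^3,\qquad \int\Ps_1(\zeta\rho)\,\rho=\int\zeta\,(\Ps_1^\ast\rho)\,\rho\gtrsim\eta .
\end{gather*}
\end{lem}

\begin{proof}
Let
\[
f(x,t):=\phi(\eta^2x)\Big[\chi_{[0,1]}(t)+\eta(1+\cos x_1)\chi_{(1,2]}(t)\Big],\qquad \zeta_0(x,t):=\chi_{[0,1]}(t)\sin x_1 .
\]
A ball of radius $r$ has $f$-mass $\lesssim r^n\min\{r^{2s},1\}\le r^{n+1}$. The total mass is $\approx\eta^{-2n}$, and a proportion $O(\eta)$ of it lies in $\{t>1\}$. We have $\Ps f=P\ast\nabla_xf$ and $\Ps^\ast f=-P(-\,\cdot)\ast\nabla_xf$, where
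\[
\nabla_xf=-\eta\,\phi(\eta^2x)\sin x_1\,\chi_{(1,2]}(t)\,e_1+O(\eta^2)\chi_{[0,2]}(t).
\]
Hence $|\Ps f|+|\Ps^\ast f|\lesssim\eta$ everywhere. In the same way, $|\Ps(\zeta_0f)|\lesssim1$.

Since $P$ vanishes for negative times, $|\Ps f|\lesssim\eta^2$ on $\{t\le1\}$. Therefore
\[
\int|\Ps f|^2f\lesssim(\eta^4+\eta\cdot\eta^2)\int f.
\]
On the other hand, $\int P(y-x,t)\sin y_1\dd y=e^{-t}\sin x_1$ for $t>0$. Using \eqref{eq:moment} to freeze the cutoff, we get for $0\le t\le1$
\[
\Ps_1^\ast f(x,t)=\eta\,\phi(\eta^2x)\sin x_1\int_1^2e^{-(\tau-t)}\dd\tau+O(\eta^2).
\]
So $\int\zeta_0(\Ps_1^\ast f)f\gtrsim\eta\int f$ when $\eta$ is small. Let $\rho$ be the normalization of $f$, and $\zeta$ the corresponding dilate of $\zeta_0$. The equality in the statement is Fubini's theorem.
\end{proof}

\subsection{A finite construction}

\begin{thm}\label{thm:finite}
For every $\varepsilon>0$ there are disjoint compact sets $F_+$, $F_-$, $F_0$, and a probability measure $\mu$ with bounded density supported on their union $F$, such that
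\[
[\mu]+\|\Ps\mu\|_\infty\lesssim1,\qquad \max\{\gamma(F_+),\gamma(F_-),\gamma(F_0)\}\le\varepsilon,\qquad \gamma^\ast(F)\le\varepsilon .
\]
\end{thm}

\begin{proof}
Let $\eta$ be small and $N:=\lceil\eta^{-5/2}\rceil$. Take $\rho$ and $\zeta$ from Lemma \ref{lem:pattern}. In the construction above use $\rho_j=\rho$, $R_j=R$ and $h_j=h$ for all $j$. Define
\[
X_j:=\Ps\rho(\oz_{Q_j}),\quad Y_j:=\Ps_1^\ast\rho(\oz_{Q_j}),\quad Z_j:=\Ps_1(\zeta\rho)(\oz_{Q_j}),\quad \zeta_j:=\frac1{p_{Q_j}}\int_{Q_j}\zeta\rho .
\]
These quadruples are independent and identically distributed. By the symmetry $x\mapsto-x$, the variables $X_j$, $Y_j$ and $\zeta_j$ have mean zero. Also $|X_j|+|Y_j|\lesssim\eta$, $|Z_j|\lesssim1$ and $|\zeta_j|\le1$.

Potentials of bounded compactly supported functions are continuous. So as $h\to0$, the moments of $X_j$, $Y_j$ and $Z_j$ tend to the corresponding integrals against $\rho$. By Lemma \ref{lem:pattern} and the Cauchy--Schwarz inequality, $\int(\Ps_1^\ast\rho)^2\rho\gtrsim\eta^2$. Hence we can fix $h$ so small that \eqref{eq:sep} holds, $N^2\varepsilon_1\le1$, and
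\[
\EE|X_j|^2\lesssim\eta^3,\qquad \EE Y_j^2\approx\eta^2,\qquad \alpha:=\EE Z_j\gtrsim\eta .
\]
Let $L$ be the first $k\le N$ with $|X_1+\dots+X_k|>1$, or $L:=N$ if there is none. Let $F$ and $\mu$ be the resulting set and measure. Lemma \ref{lem:tree}(a),(c) gives $[\mu]+\|\Ps\mu\|_\infty\lesssim1$. By Kolmogorov's maximal inequality,
\begin{equation}\label{eq:stop}
\PP(L<N)\le N\,\EE|X_1|^2\lesssim\eta^{1/2}.
\end{equation}
Note also that every positive measure $\nu$ with $[\nu]\le1$ satisfies
\begin{equation}\label{eq:leaf}
\nu(F_w)\lesssim p_w\qquad\text{for every leaf }w .
\end{equation}

\emph{The sets $F_\pm$ and $F_0$.}
Let $F_\pm$ be the union of the cubes $F_w$ for which $\pm\sum_{j\le L}Y_j>\eta^{-1/8}$. Let $F_0$ be the union of the remaining ones. By Lemma \ref{lem:tree}(b), $\pm\Ps_1^\ast\mu\ge\frac12\eta^{-1/8}$ on $F_\pm$. If $\nu$ is admissible for $\gamma(F_\pm)$, then, since $\mu$ has bounded density,
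\[
\tfrac12\eta^{-1/8}\nu(F_\pm)\le\bigg|\int\Ps_1^\ast\mu\dd\nu\bigg|=\bigg|\int\Ps_1\nu\dd\mu\bigg|\le1 .
\]
So $\gamma(F_\pm)\le2\eta^{1/8}$. By \eqref{eq:leaf}, \eqref{eq:stop} and the Berry--Esseen inequality,
\[
\gamma(F_0)\lesssim\PP(L<N)+\PP\bigg(\Big|\sum_{j\le N}Y_j\Big|\le\eta^{-1/8}\bigg)\lesssim\eta^{1/2}+\frac{\eta^{-1/8}}{\eta\sqrt N}+\frac1{\sqrt N}\lesssim\eta^{1/8}.
\]

\emph{The capacity $\gamma^\ast(F)$.}
Put $\psi_k:=\zeta_1+\dots+\zeta_k$ and $\psi_0:=0$. Let $\psi$ be the function on $F$ that equals $\psi_L$ on each cube $F_w$. Then $|\psi|\le N$ and $\int|\psi|\dd\mu=\EE|\psi_L|\le\sqrt N$.

We repeat the proof of \eqref{eq:recursion} for the signed measure $\psi\mu$. Consider a node of length $j-1$ that is not a leaf. After rescaling, the part of $\psi\mu$ that belongs to its child $Q$ has total variation at most $Np_Q$. By optional stopping, its total mass is $p_Q\psi_j=\int_Q(\psi_{j-1}+\zeta)\rho$. So Lemma \ref{lem:discrete} applies with $f=(\psi_{j-1}+\zeta)\rho$ and $A=N\|\rho\|_\infty$. Iterating, we find that on each $F_w$
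\[
\bigg|\Ps_1(\psi\mu)-\sum_{j\le L}\big(\psi_{j-1}X_j\cdot e_1+Z_j\big)\bigg|\le N^2\varepsilon_1+C|\psi_L| .
\]
Hence $|\Ps_1(\psi\mu)-\alpha N|\le V$ on $F_w$, where
\[
V:=\bigg|\sum_{j\le L}\psi_{j-1}X_j\bigg|+\bigg|\sum_{j\le L}(Z_j-\alpha)\bigg|+\alpha(N-L)+1+C|\psi_L| .
\]
The two sums are stopped martingales, with second moments $\lesssim N^2\eta^3$ and $\lesssim N$ respectively. Together with \eqref{eq:stop}, this gives
\[
\EE V\lesssim N\eta^{3/2}+\sqrt N+\alpha N\eta^{1/2}.
\]
Let $\nu$ be admissible for $\gamma^\ast(F)$. By \eqref{eq:leaf} and Fubini's theorem,
\[
\alpha N\,\nu(F)\le\int\Ps_1(\psi\mu)\dd\nu+C\,\EE V=\int\psi\,\Ps_1^\ast\nu\dd\mu+C\,\EE V\le\sqrt N+C\,\EE V .
\]
Since $\alpha\gtrsim\eta$, we conclude that $\gamma^\ast(F)\lesssim(\eta\sqrt N)^{-1}+\eta^{1/2}\lesssim\eta^{1/4}$. Taking $\eta$ small enough finishes the proof.
\end{proof}

\subsection{Proof of Theorem C}
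We begin with part (2). In Theorem \ref{thm:finite} we have $\gamma(F)\gtrsim1$. If $\gamma(F_+\cup F_-)\ge\sqrt\varepsilon$, take $F_1:=F_+$ and $F_2:=F_-$. Otherwise take $F_1:=F_+\cup F_-$ and $F_2:=F_0$. In both cases, for $\varepsilon<1$, we have $\gamma(F_1\cup F_2)>0$ and
\[
\gamma(F_1)+\gamma(F_2)\lesssim\sqrt\varepsilon\,\gamma(F_1\cup F_2).
\]
Since $\varepsilon$ is arbitrary, \eqref{eq:chain} gives (2).

For part (1) we iterate two kinds of patterns.
\begin{itemize}
\item For odd $j$, take the measure of Theorem \ref{thm:finite} with $\varepsilon=4^{-j}$, multiply it by $2^{-j}$, and let $\rho_j$ be the normalization. Then $\gamma^\ast(\supp\rho_j)\le2^{-j}$.
\item For even $j$, let $\rho_j$ be the normalization of $\phi(2^{-j}x)\chi_{[0,1]}(t)$. This function has mass $\approx2^{jn}$, and its support is covered by $O(2^{jn})$ open unit balls. So $\supp\rho_j$ is covered by a finite family $\mathcal B_j$ of open balls with $\sum_{B\in\mathcal B_j}r(B)^{n+1}\lesssim1$.
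\end{itemize}
In both cases $[\rho_j]\lesssim1$ and $\|\Ps\rho_j\|_\infty\lesssim2^{-j}$. For even $j$ this is seen as in Lemma \ref{lem:pattern}.

Let $U_j$ be the union of the closures of the cells in $\mathcal A_j$. It lies within distance $\sqrt n\,h_j$ of $\supp\rho_j$. So we can choose $h_j$ so small that \eqref{eq:sep} holds, $\varepsilon_j\le2^{-j}$, and
\[
\gamma^\ast(U_j)\le2^{1-j}\quad\text{for odd }j,\qquad U_j\subset\bigcup_{B\in\mathcal B_j}B\quad\text{for even }j .
\]
By \eqref{eq:sep}, the compact sets $G_k:=\bigcup_{|w|=k}\Phi_w(U_{k+1})$ decrease. Put $G:=\bigcap_kG_k$.

Let $\mu^{(k)}$ be the measure constructed with the constant stopping time $L=k+1$. It is supported on $G_k$, and Lemma \ref{lem:tree} gives $[\mu^{(k)}]+\|\Ps\mu^{(k)}\|_\infty\lesssim1$. A weak limit is a probability measure on $G$ with the same bounds. Hence $\gamma(G)>0$ and $\mathcal H^{n+1}_{p_s}(G)>0$.

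For odd $k$, the balls $\Phi_w(B)$ with $|w|=k$ and $B\in\mathcal B_{k+1}$ cover $G$. Their radii tend to $0$ uniformly as $k\to\infty$. The sum of the $(n+1)$-th powers of the radii is $\lesssim\sum_{|w|=k}p_w=1$. Hence $\mathcal H^{n+1}_{p_s}(G)<\infty$.

Finally, let $\nu$ be admissible for $\gamma^\ast(G)$, and let $w=w'Q$ be a word of even length $k\geq2$. Let $\nu'$ be the restriction of $\nu$ to $\Phi_w(U_{k+1})$, and $\nu'':=\nu-\nu'$. By \eqref{eq:sep}, $\nu'$ is supported in the ball $B:=\Phi_{w'}(B(\oz_Q,h_k/20))$. The sets $\Phi_{w'}(Q)$ of different words of length $k$ are disjoint, so $\nu''$ gives no mass to $8B\subset\Phi_{w'}(Q)$.

By \eqref{eq:CZ} and $[\nu]\le1$, we have $|\Ps^\ast\nu'|\lesssim1$ outside $2B$, and $\Ps^\ast\nu''$ has oscillation $O(1)$ on $3B$. It follows that $\Ps^\ast\nu''=\Ps^\ast\nu-\Ps^\ast\nu'$ is $O(1)$ on $3B\setminus2B$, and hence on all of $3B$. So $\|\Ps^\ast\nu'\|_\infty\lesssim1$, and by homogeneity
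\[
\nu\big(\Phi_w(U_{k+1})\big)\lesssim p_w\,\gamma^\ast(U_{k+1})\le2^{-k}p_w .
\]
Summing over $w$ and letting $k\to\infty$, we get $\nu=0$. Thus $\gamma(G^\ast)=\gamma^\ast(G)=0$.

By \eqref{eq:chain}, $\Gp(G)>0$ and $\Ga(G^\ast)=0$. Since $P(-x,-t)=P(x,-t)$, we also have $\Gt(G)\le\Gp(G^\ast)=0$. \qed

\begin{thebibliography}{HMPr}

\bibitem[BG]{BG} Blumenthal, R. M., Getoor, R. K.: Some theorems on stable processes. Transactions of the American Mathematical Society \textbf{95}(2), 263--273 (1960).

\bibitem[G]{G} Garnett, J.: Positive length but zero analytic capacity. Proceedings of the American Mathematical Society \textbf{24}, 696--699 (1970).

\bibitem[H1]{H1} Hern\'andez, J.: Removable singularities for Lipschitz fractional caloric functions in time varying domains. arXiv:2412.18402.

\bibitem[H2]{H2} Hern\'andez, J.: The fractional Lipschitz caloric capacity of Cantor sets. arXiv:2506.00712.

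\bibitem[HMPr]{HMPr} Hern\'andez, J., Mateu, J., Prat, L.: On fractional parabolic BMO and $\mathrm{Lip}_\alpha$ caloric capacities. arXiv:2412.16520.

\bibitem[LSt]{LSt} Lewy, H., Stampacchia, G.: On the smoothness of superharmonics which solve a minimum problem. Journal d'Analyse Math\'ematique \textbf{23}, 227--236 (1970).

\bibitem[MaPr]{MaPr} Mart\'in-Ag\"uera, \`A., Prat, L.: Fractional caloric capacities: equality and subadditivity. arXiv:2612.16295.

\bibitem[MPrT]{MPrT} Mateu, J., Prat, L., Tolsa, X.: Removable singularities for Lipschitz caloric functions in time varying domains. Revista Matem\'atica Iberoamericana \textbf{38}(2), 547--588 (2022).

\bibitem[MT]{MT} Mateu, J., Tolsa, X.: Riesz transforms and harmonic $\mathrm{Lip}_1$-capacity in Cantor sets. Proceedings of the London Mathematical Society \textbf{89}(3), 676--696 (2004).

\bibitem[MTV]{MTV} Mateu, J., Tolsa, X., Verdera, J.: The planar Cantor sets of zero analytic capacity and the local $T(b)$-theorem. Journal of the American Mathematical Society \textbf{16}(1), 19--28 (2003).

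\bibitem[Si]{Si} Silvestre, L.: Regularity of the obstacle problem for a fractional power of the Laplace operator. Communications on Pure and Applied Mathematics \textbf{60}(1), 67--112 (2007).

\bibitem[T1]{T1} Tolsa, X.: Painlev\'e's problem and the semiadditivity of analytic capacity. Acta Mathematica \textbf{190}, 105--149 (2003).

\bibitem[T2]{T2} Tolsa, X.: Calder\'on-Zygmund capacities and Wolff potentials on Cantor sets. Journal of Geometric Analysis \textbf{21}, 195--223 (2011).

\bibitem[V]{V} Volberg, A.: Calder\'on-Zygmund Capacities and Operators on Nonhomogeneous Spaces. CBMS Regional Conference Series in Mathematics 100. American Mathematical Society, Providence (2003).

\end{thebibliography}
\end{document}
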